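\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[Eigenvalues of Canonical Systems]{Eigenvalues of Canonical Systems of Arbitrary Size via Matrix Weighted Haar Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Romanov and Woracek answered a question of de Branges by characterizing the $2\times2$ canonical systems with discrete spectrum. We solve the corresponding problem for systems of every size. The solution follows from a two-sided estimate for the number of eigenvalues in $(-r,r)$, which holds for every Hamiltonian and every $r$, with constants that have the optimal dependence on the size. To our knowledge this estimate is new even for $2\times2$ systems. It decides membership of the resolvent in every operator ideal, and it applies to self-adjoint ordinary differential operators of any order. The proof rests on Haar functions adapted to a matrix weight, a matrix embedding theorem, and a T1 theorem for a well-localized Volterra operator.
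\end{abstract}

\maketitle

\section{Introduction}

Throughout, $d\ge1$ is an integer and $J$ is a $d\times d$ matrix with $J^*=J^{-1}=-J$. A \emph{Hamiltonian} on $(a,b)$, where $-\infty\le a<b\le\infty$, is a locally integrable function $H$ whose values are positive semi-definite $d\times d$ matrices. It is a matrix weight that may be singular at every point. We write $L^2(H)$ for the Hilbert space of $\C^d$-valued functions, modulo those of norm zero, with
\[
\|f\|^2\equiv\int_a^b\langle H(t)f(t),f(t)\rangle\,dt<\infty .
\]
The associated \emph{canonical system} is the eigenvalue problem
\begin{equation}\label{eqn:system}
Jy'(t)=zH(t)y(t).
\end{equation}
Symmetric ordinary differential equations of any order can be brought to this form. Two basic questions about \eqref{eqn:system} are: for which $H$ is the spectrum discrete, and how many eigenvalues lie in $(-r,r)$?

For real $2\times2$ systems much is known. Kac and Krein \cite{KK} settled the first question for strings, which correspond to diagonal $H$, and de Branges \cite{dB} asked for the answer in general. It was found some fifty years later by Romanov and Woracek \cite{RW}. Suppose that $H=(h_{jk})$ is integrable near $a$ but not near $b$. After a constant rotation one may assume that $h_{11}$ is integrable, since otherwise the spectrum is not discrete. Then the spectrum is discrete exactly when
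\begin{equation}\label{eqn:RW}
\lim_{t\to b}\ \int_t^b h_{11}\cdot\int_a^t h_{22}=0 .
\end{equation}
The same paper describes the distribution of the eigenvalues relative to comparison functions of order greater than one. Remling and Scarbrough \cite{RS} used oscillation theory to estimate the distance from $0$ to the essential spectrum. Langer, Reiffenstein and Woracek \cite{LRW} then determined a Stieltjes transform of the counting function up to universal constants. This allowed them to characterize the systems with resolvent in the Schatten class $\mathcal S_p$ for $0<p<2$, including the trace class.

We are interested in arbitrary $d$. The arguments just mentioned rely on scalar weights, on the Pr\"ufer angle, or on $2\times2$ determinants. When $d>2$, different directions in $\C^d$ can grow and decay at unrelated rates, and these directions can rotate. The classical linear asymptotics of the counting function \cite{GK} concern integrable $H$, and they do not determine the growth when the leading coefficient vanishes. To our knowledge, both questions have been open for $d>2$. Even for $d=2$, we know of no formula that gives the counting function itself, up to constants, at each $r$.

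The goal of this paper is to answer both questions for every $d$. The method comes from harmonic analysis with matrix weights. Bickel and Wick \cite{BW}, extending work of Nazarov, Treil and Volberg \cite{NTV}, bounded well-localized operators between matrix weighted spaces by using Haar functions adapted to the weight together with a matrix Carleson embedding theorem. We observe that the solution operator of \eqref{eqn:system} is well-localized with respect to the Haar functions adapted to $H$, and that the Gram matrices of these functions govern the spectrum.

\subsection{The Main Results}

Let $S_0$ be the set of pairs $(y,f)\in L^2(H)\times L^2(H)$ such that $y$ has an absolutely continuous representative with compact support in $(a,b)$ satisfying $Jy'=Hf$. A \emph{self-adjoint realization} of \eqref{eqn:system} is a self-adjoint linear relation $A$ in $L^2(H)$ that contains $S_0$; see \cite{BHSW,LM}. Relations are needed only because $H$ may be singular. Such an $A$ is the orthogonal sum of a purely multivalued part and a self-adjoint operator $A_{\op}$, and all spectral notions refer to $A_{\op}$. Let
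\[
N_A(r)\in\{0,1,\dots,\infty\}
\]
be the dimension of the spectral subspace for $(-r,r)$. We write $X^+$ for the Moore--Penrose inverse of a matrix $X$, and $\|X\|$ for its operator norm.

\begin{definition}\label{def:kappa}
For $a<s\le t\le u<b$, set $\Omega(s,t)\equiv\int_s^tH$ and
\[
G(s,t,u)\equiv\Omega(s,t)\,\Omega(s,u)^+\,\Omega(t,u).
\]
This matrix is positive semi-definite by Lemma \ref{lem:haar} below. Define
\[
\gamma(s,t,u)\equiv\big\|G(s,t,u)^{\frac12}\,J\,G(s,t,u)^{\frac12}\big\| .
\]
For $r>0$, let $\kappa(r)$ be the supremum of all $k\ge0$ for which there are points
\[
a<s_1<t_1<u_1<s_2<\dots<s_k<t_k<u_k<b
\]
with $\gamma(s_j,t_j,u_j)>1/r$ for every $j$.
\end{definition}

Thus $\kappa$ is computed from the primitive of $H$ alone, without solving any differential equation. Our first result says that it counts eigenvalues.

\begin{theorem}\label{thm:count}
Let $H$ be a $d\times d$ Hamiltonian and let $A$ be a self-adjoint realization of \eqref{eqn:system}. Then for every $r>0$,
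\[
\kappa(r)\ \le\ N_A(r)\ \le\ d\,\big(\kappa(72\,d\,r)+1\big).
\]
\end{theorem}

There is no assumption on the endpoints, the deficiency indices, the boundary conditions, or the regularity and rank of $H$. Both occurrences of $d$ on the right are needed; see Remark \ref{rem:sharp}. When one endpoint is regular, the discreteness criterion reduces to a single limit.

\begin{theorem}\label{thm:discrete}
Suppose that $H$ is integrable near $a$, and let $A$ be a self-adjoint realization of \eqref{eqn:system}. Let $P$ be the orthogonal projection of $\C^d$ onto
\[
\Lambda\equiv\Big\{e\in\C^d:\int_a^b\langle He,e\rangle\,dt<\infty\Big\},
\]
let $P^\perp$ be the complementary projection, and set
\[
L\equiv\limsup_{t\to b}\Big\|\Big(\int_t^bPHP\Big)^{\frac12}J\,\Big(\int_a^tP^\perp HP^\perp\Big)^{\frac12}\Big\|\in[0,\infty].
\]
\begin{itemize}
\item[$(i)$] If $P^\perp JP^\perp\ne0$, then $0\in\ess(A)$.
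\item[$(ii)$] If $P^\perp JP^\perp=0$, then
\[
\frac1{72\,d\,L}\le\dist\big(0,\ess(A)\big)\le\frac1L .
\]
\end{itemize}
In particular, the spectrum of $A$ is discrete if and only if $P^\perp JP^\perp=0$ and $L=0$.
\end{theorem}

For real $2\times2$ systems with $\Lambda=\C\oplus0$, the last statement is \eqref{eqn:RW}. For every $d$, discreteness depends only on the two diagonal blocks $PHP$ and $P^\perp HP^\perp$.

Theorem \ref{thm:count} also locates the individual eigenvalues. Let $\gamma_k$ be the supremum of $\min_{j\le k}\gamma(s_j,t_j,u_j)$ over all configurations of $k$ triples ordered as in Definition \ref{def:kappa}.

\begin{corollary}\label{cor:ideal}
The spectrum of $A$ is discrete if and only if $\gamma_k\to0$. In that case, list the eigenvalues with multiplicity so that $|\lambda_1|\le|\lambda_2|\le\cdots$, with $|\lambda_k|=\infty$ once they are exhausted. Then
\[
|\lambda_k|\le\frac1{\gamma_k}\le72\,d\,|\lambda_{dk+1}|\qquad\forall k\ge1 .
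\]
Hence $(A-i)^{-1}$ belongs to a nonzero operator ideal of compact operators if and only if the diagonal operator with entries $\min(1,\gamma_k)$ does. In particular, for each $0<p<\infty$,
\[
(A-i)^{-1}\in\mathcal S_p\quad\text{if and only if}\quad\int_1^\infty\kappa(r)\,\frac{dr}{r^{p+1}}<\infty .
\]
\end{corollary}

Finally, consider a general symmetric system
\begin{equation}\label{eqn:general}
Jy'+Qy=zWy,
\end{equation}
where $Q=Q^*$ and $W\ge0$ are locally integrable. Its realizations in $L^2(W)$ are defined as above, using the equation $Jy'+Qy=Wf$.

\begin{corollary}\label{cor:general}
Let $A$ be a self-adjoint realization of \eqref{eqn:general} and let $\lambda\in\mathbb R$. Let $Y$ be a fundamental matrix of \eqref{eqn:general} at $z=\lambda$ that equals the identity at some point, and compute $\kappa$ from $H=Y^*WY$. Then the dimension of the spectral subspace of $A$ for $(\lambda-r,\lambda+r)$ lies between $\kappa(r)$ and $d(\kappa(72dr)+1)$. If $Q$ and $W$ are integrable near $a$, then Theorem \ref{thm:discrete}, applied to this $H$, describes $\dist(\lambda,\ess(A))$.
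\end{corollary}

Symmetric scalar equations of order $d$ are of the form \eqref{eqn:general}; see \cite{Wa}. For them, $\Omega(s,t)$ is the Gram matrix on $(s,t)$ of a basis of solutions at the single energy $\lambda$. For instance, for $(-1)^m(\rho\,y^{(m)})^{(m)}=zwy$ the solutions at $\lambda=0$ are given by quadratures. We therefore obtain explicit criteria for every order and for all positive $\rho$ and $w$ with $1/\rho$ and $w$ locally integrable.

\begin{remark}\label{rem:two}
For real $2\times2$ systems with $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, we have $G^{\frac12}JG^{\frac12}=\sqrt{\det G}\,J$. Hence
\[
\gamma(s,t,u)^2=\frac{\det\Omega(s,t)\,\det\Omega(t,u)}{\det\Omega(s,u)},
\]
where $0/0=0$. The algorithm of \cite{LRW} for the growth of the monodromy matrix counts intervals with $\det\Omega(s,u)=r^{-2}$ instead. That count cannot replace $\kappa$ in Theorem \ref{thm:count}. Indeed, let $H=\diag(e^{-t},e^t)$ on $(0,b)$ with $b<\infty$. By \eqref{eqn:min} below, $G(s,t,u)\le\diag(e^{-t},e^t)$. So $\gamma\le1$, and $N_A(1/144)\le2$ for every $b$. However, $\det\Omega(s,u)=4\sinh^2\frac{u-s}2$, so for each fixed threshold the number of such intervals grows linearly in $b$.
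\end{remark}

\begin{remark}
Our estimates count positive and negative eigenvalues together, and they do not give asymptotic constants. The number $72$ has not been optimized. For $d=2$, the bounds of \cite{RS} on the essential spectrum have better constants than Theorem \ref{thm:discrete}.
\end{remark}

\subsection{Summary and Outline of the Paper}

Section \ref{sec:haar} introduces the Haar functions adapted to $H$. They are those of \cite{BW}, with an arbitrary splitting point and without invertibility of the weight. The matrix $G(s,t,u)$ is their Gram matrix. The new point in that section is Lemma \ref{lem:freeze}, which lets us replace a moving family of Haar functions by two fixed matrices.

Section \ref{sec:embedding} contains the embedding theorem that we need, for averages over a nested family of intervals.

In Section \ref{sec:volterra} we state a T1 theorem for the Volterra operator that solves $Jy'=Hf$, and we deduce Theorem \ref{thm:count} from it. This deduction follows Glazman's splitting method \cite{Gz} and the way Edmunds, Evans and Harris \cite{EEH} estimate approximation numbers of scalar Hardy operators.

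The T1 theorems of \cite{BW} do not apply directly, because a Hamiltonian need not be an $A_2$ weight. That hypothesis was removed in \cite{BCTW}, but testing conditions of the kind used there would involve iterated integrals of $H$. We need a stronger statement, in which a condition on $G$ alone suffices. It is proved in Section \ref{sec:proofs}, along with the remaining results.

\section{Weighted Haar Functions}\label{sec:haar}

For a positive semi-definite matrix $X$, write $X[e]\equiv\langle Xe,e\rangle$. We will use two elementary facts repeatedly.

\begin{lemma}\label{lem:matrix}
Let all matrices below be $d\times d$.
\begin{itemize}
\item[$(i)$] If $X_1X_1^*\le ZZ^*$ and $X_2X_2^*\le ZZ^*$, then $\|X_2^*JX_1\|\le\|Z^*JZ\|$. In particular, $\|X^{\frac12}JX^{\frac12}\|$ is a nondecreasing function of $X\ge0$.
\item[$(ii)$] If $0\le X_k\le X$ and $X_k\to X$, then for each $\varepsilon>0$ we have $X_k\ge(1-\varepsilon)X$ for all large $k$.
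\end{itemize}
\end{lemma}

\begin{proof}
In $(i)$ we can write $X_j=ZC_j$ with contractions $C_j$. In $(ii)$, the matrix $X-X_k$ vanishes on $\ker X$ and tends to zero, while $X$ is bounded below on $(\ker X)^\perp$.
\end{proof}

Fix a compact interval $I=[s,u]\subset(a,b)$. For $f\in L^2(H)$ and $t\in I$, put
\[
\xi_f(t)\equiv\int_s^tHf .
\]
If $\Omega(s,t)e=0$, then $He=0$ almost everywhere on $[s,t]$. So $\xi_f(t)$ lies in the range of $\Omega(s,t)$. The orthogonal projection of $f$ onto the functions $\one_Ie$, $e\in\C^d$, is the weighted expectation
\[
E_If\equiv\one_I\,\Omega(s,u)^+\xi_f(u).
\]
Since projections are contractions,
\begin{equation}\label{eqn:average}
\Omega(s,u)^+[\xi_f(u)]\le\|\one_If\|^2 .
\end{equation}
Equivalently, $\xi_f(u)=\Omega(s,u)^{\frac12}v$ for a vector $v$ with $|v|\le\|\one_If\|$. Let $L^2_0(I)$ be the space of all $f\in L^2(H)$ that are supported in $I$ and satisfy $\int_IHf=0$.

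\begin{definition}
For $t\in I$ and $e\in\C^d$, the \emph{Haar function on $I$ adapted to $H$ and split at $t$} is
\[
h_{t,e}\equiv\one_{[s,t]}e-E_I\big(\one_{[s,t]}e\big)\in L^2_0(I).
\]
\end{definition}

\begin{lemma}\label{lem:haar}
Let $G=G(s,t,u)$ and $h=h_{t,e}$. Then $\xi_h(t)=Ge$, the matrix $G$ is positive semi-definite, and
\begin{equation}\label{eqn:min}
\|h\|^2=G[e]=\min_{c\in\C^d}\big(\Omega(s,t)[e-c]+\Omega(t,u)[c]\big).
\end{equation}
Moreover,
\begin{equation}\label{eqn:flux}
|\langle\xi_f(t),e\rangle|^2\le\|f\|^2\,G[e]\qquad\forall f\in L^2_0(I).
\end{equation}
\end{lemma}

\begin{proof}
Let $X=\Omega(s,t)$ and $Y=\Omega(t,u)$. Since $X(X+Y)^+(X+Y)=X$, we have
\[
\xi_h(t)=Xe-X(X+Y)^+Xe=X(X+Y)^+Ye=Ge .
\]
Every $f\in L^2_0(I)$ is orthogonal to the constants on $I$, so
\[
\langle f,h\rangle_{L^2(H)}=\langle f,\one_{[s,t]}e\rangle_{L^2(H)}=\langle\xi_f(t),e\rangle .
\]
Taking $f=h$ gives $\|h\|^2=\langle Ge,e\rangle$ for all $e$, and hence $G\ge0$. The Cauchy--Schwarz inequality now gives \eqref{eqn:flux}. Finally, $\|h\|$ is the distance from $\one_{[s,t]}e$ to the functions $\one_Ic$, which proves \eqref{eqn:min}.
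\end{proof}

The matrix $G$ is the parallel sum of $X$ and $Y$ in the sense of Anderson and Duffin \cite{AD}. When $X$ and $Y$ are invertible, $XG^{-1}X=XY^{-1}X+X$ is the matrix that is diagonalized in \cite{BW} to produce an orthonormal Haar basis.

Set $\gamma(I)\equiv\sup_{t\in I}\gamma(s,t,u)$. By \eqref{eqn:min}, the matrix $G$ is monotone and jointly homogeneous in $(X,Y)$. Together with both parts of Lemma \ref{lem:matrix}, this gives
\begin{equation}\label{eqn:inner}
\gamma(I)=\sup\{\gamma(K):K\text{ a compact subinterval of }(s,u)\}.
\end{equation}

As $t$ moves, the Haar functions mix the directions of $\C^d$ in a complicated way. The next lemma provides a fixed decomposition of the identity that works for all $t$ in a subinterval carrying at most half of the mass.

\begin{lemma}\label{lem:freeze}
Suppose that $K=[p,q]\subset I$ satisfies $\Omega(p,q)\le\frac12\Omega(s,u)$. Define
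\[
\Omega_0\equiv\Omega(s,p)+\Omega(q,u),\qquad R_-\equiv\Omega(s,p)\Omega_0^+,\qquad R_+\equiv\Omega(q,u)\Omega_0^+ .
\]
Then $R_-+R_+$ is the orthogonal projection onto the range of $\Omega(s,u)$, and for all $t\in K$,
\[
R_+\Omega(s,t)R_+^*\le6\,G(s,t,u),\qquad R_-\Omega(t,u)R_-^*\le6\,G(s,t,u).
\]
\end{lemma}

\begin{proof}
We have $\frac12\Omega(s,u)\le\Omega_0\le\Omega(s,u)$. So these matrices have the same range and $\Omega_0^+\le2\Omega(s,u)^+$. This gives the first assertion.

Let $f$ be supported in $[s,t]$ and put $x=\int_IHf$. We cancel the mean of $f$ outside $K$ by setting
\[
g\equiv f-\one_{I\setminus K}\,\Omega_0^+x\in L^2_0(I).
\]
By \eqref{eqn:average}, the subtracted term has squared norm $\Omega_0^+[x]\le2\|f\|^2$. Hence $\|g\|^2\le(1+\sqrt2)^2\|f\|^2\le6\|f\|^2$. Since $t\in K$, we have $\xi_g(t)=x-R_-x=R_+x$. Therefore \eqref{eqn:flux} gives
\[
|\langle R_+x,e\rangle|^2\le6\|f\|^2\,G(s,t,u)[e].
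\]
For $f=\one_{[s,t]}R_+^*e$, both $\langle R_+x,e\rangle$ and $\|f\|^2$ equal $\Omega(s,t)[R_+^*e]$. This proves the first inequality.

If instead $f$ is supported in $[t,u]$, the same construction gives $\xi_g(t)=-R_-x$. The choice $f=\one_{[t,u]}R_-^*e$ then proves the second.
\end{proof}

\section{Matrix Embedding Theorem}\label{sec:embedding}

The embedding theorem of \cite{BW} requires an $A_2$ weight, and Culiuc and Treil \cite{CT} proved it for all matrix weights. We only need averages over the nested intervals $[p,t]$, but we need them under a hypothesis of Muckenhoupt type rather than a Carleson condition. For $d=1$, the following is Muckenhoupt's form of Hardy's inequality \cite{Mu}.

\begin{theorem}\label{thm:hardy}
Let $V$ and $W$ be integrable positive semi-definite $d\times d$ matrix functions on $[p,q]$ such that
\[
\Big\|\Big(\int_t^qV\Big)^{\frac12}\Big(\int_p^tW\Big)^{\frac12}\Big\|\le C_0\qquad\forall t\in[p,q].
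\]
Then for every $f\in L^2(W)$, the function $x(t)=\int_p^tWf$ satisfies
\[
\|x\|_{L^2(V)}\le2\,d\,C_0\,\|f\|_{L^2(W)} .
\]
\end{theorem}

By reflection, the same statement holds with the roles of $p$ and $q$ exchanged.

The constant comes from twice the sum of the singular values of the matrix in the hypothesis. For time-invariant linear systems, this is the Enns--Glover bound \cite{Gl}. Our proof is a Bellman function argument, as in \cite{CT}. The function we use is the balanced metric familiar from model reduction, whose time-varying form is studied in \cite{SR}. We claim no novelty for these ingredients, and we give the proof because we need this exact statement.

\begin{lemma}\label{lem:lyapunov}
Suppose that all eigenvalues of $B$ are positive, that $Y\ge0$, and that $XB+B^*X=Y$. Then $Y\le2(\tr B)X$.
\end{lemma}

\begin{proof}
Differentiating $e^{-\tau B^*}Xe^{-\tau B}$ in $\tau$ shows that $X=\int_0^\infty e^{-\tau B^*}Ye^{-\tau B}\,d\tau$. By continuity we may therefore assume that $Y>0$, and then $X>0$. The positive matrix $X^{-\frac12}YX^{-\frac12}$ has trace $\tr(B+X^{-1}B^*X)=2\tr B$, so its norm is at most $2\tr B$.
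\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hardy}]
Fix $C_1>C_0$. For small $\varepsilon>0$, the positive definite matrices
\[
M(t)\equiv\varepsilon\,\mathrm{Id}+\int_p^tW,\qquad N(t)\equiv\varepsilon\,\mathrm{Id}+\int_t^qV
\]
satisfy $\|N^{\frac12}M^{\frac12}\|\le C_1$ on $[p,q]$. Define
\[
\Theta\equiv M^{-\frac12}\big(M^{\frac12}NM^{\frac12}\big)^{\frac12}M^{-\frac12}.
\]
This function is positive definite and absolutely continuous, and $\Theta M\Theta=N$. Differentiating the last identity gives, almost everywhere,
\[
(-\Theta')B+B^*(-\Theta')=V+\Theta W\Theta,\qquad\text{where }B\equiv M\Theta .
\]
The matrix $B$ is similar to $(M^{\frac12}NM^{\frac12})^{\frac12}$, so its eigenvalues lie in $(0,C_1]$. With $c=2dC_1$, Lemma \ref{lem:lyapunov} gives $-\Theta'\ge c^{-1}(V+\Theta W\Theta)$. Since $x'=Wf$, it follows that
\[
\frac d{dt}\Theta[x]\le-c^{-1}V[x]-c^{-1}W[\Theta x]+2\operatorname{Re}\langle W\Theta x,f\rangle\le-c^{-1}V[x]+c\,W[f].
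\]
Integrate over $[p,q]$, using $x(p)=0$ and $\Theta\ge0$. This gives $\|x\|_{L^2(V)}\le c\|f\|_{L^2(W)}$. Now let $C_1$ decrease to $C_0$.
\end{proof}

\section{The Well-Localized Volterra Operator}\label{sec:volterra}

For a compact interval $I=[s,u]\subset(a,b)$ and $f\in L^2_0(I)$, define
\[
Tf(t)\equiv J^{-1}\int_s^tHf\quad\text{for }t\in I,\qquad Tf(t)\equiv0\quad\text{for }t\notin I .
\]
Then $Tf$ is absolutely continuous and $(Tf,f)\in S_0$. In particular, $T$ maps every Haar function on $I$ to a function supported in $I$. This is the sense in which $T$ is well-localized.

We will use Green's formula: if $Jy'=Hf$ and $J\tilde y'=Hg$, then
\begin{equation}\label{eqn:green}
\frac d{dt}\langle Jy,\tilde y\rangle=\langle Hf,\tilde y\rangle-\langle Hy,g\rangle .
\end{equation}

Let $\tau(I)$ be the best constant in the testing condition
\[
\|Th_{t,e}\|\le\tau(I)\,\|h_{t,e}\|\qquad\forall t\in I,\ e\in\C^d .
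\]
Our T1 theorem says that this condition controls the norm of $T$, and that the weaker quantity $\gamma(I)$ already does.

\begin{theorem}\label{thm:T1}
For every Hamiltonian $H$ and every compact interval $I\subset(a,b)$,
\[
\gamma(I)\le\tau(I)\le\|T\|_{L^2_0(I)\to L^2(H)}\le72\,d\,\gamma(I).
\]
\end{theorem}

We prove this in Section \ref{sec:proofs}. To deduce Theorem \ref{thm:count} from it, we need two standard lemmas. The first can be found in \cite{BHSW,LM}, and the second is the usual duality between packing and piercing intervals.

\begin{lemma}\label{lem:deficiency}
If $A$ is a self-adjoint realization, then $\overline{S_0}$ has codimension at most $d$ in $A$.
\end{lemma}

\begin{proof}
By \eqref{eqn:green}, $S_0$ is symmetric. The codimension in question is its deficiency index, so it suffices to bound the dimension of the space of $y$ with $(y,iy)\in S_0^*$.

Given such a $y$, choose a locally absolutely continuous $y_0$ with $Jy_0'=iHy$. For $g\in L^2_0(I)$, the definition of the adjoint and \eqref{eqn:green} give
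\[
\langle y,g\rangle_{L^2(H)}=\langle iy,Tg\rangle_{L^2(H)}=\int_I\langle Hy_0,g\rangle\,dt .
\]
Hence $\one_I(y-y_0)=\one_Ic$ in $L^2(H)$ for some $c\in\C^d$. The admissible vectors $c$ form a nonempty affine subspace of $\C^d$ that decreases as $I$ grows. So one $c$ works for every $I$. Then $y_0+c$ represents $y$ and solves \eqref{eqn:system} with $z=i$. The solutions of that equation form a space of dimension $d$.
\end{proof}

\begin{lemma}\label{lem:pierce}
Let $\mathcal F$ be a family of compact subintervals of a bounded interval, with no $k+1$ pairwise disjoint members. Then there is a set of at most $k$ points that meets every member of $\mathcal F$.
\end{lemma}

\begin{proof}
We use induction on $k$; the case of empty $\mathcal F$ is trivial. Let $c$ be the infimum of the right endpoints of the members. Each member either contains $c$ or lies strictly to the right of $c$. A finite disjoint family of members of the second kind can be enlarged by a member whose right endpoint is close enough to $c$. So there are no $k$ disjoint members of the second kind, and the inductive hypothesis applies to them.
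\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}, assuming Theorem \ref{thm:T1}]
By definition, $\kappa(r)$ is the supremum of the numbers of pairwise disjoint compact intervals $I$ with $\gamma(I)>1/r$.

For the lower bound, take $k$ such intervals. By Theorem \ref{thm:T1}, each of them supports a pair $(y_j,f_j)\in S_0\subset A$ with $\|f_j\|<r\|y_j\|$. The supports are disjoint. So every nontrivial linear combination $(y,f)$ of these pairs satisfies
\[
\|A_{\op}y\|\le\|f\|<r\|y\|.
\]
Such a $y$ cannot be orthogonal to the spectral subspace for $(-r,r)$. Hence $N_A(r)\ge k$.

For the upper bound, let $k=\kappa(72dr)$, which we may assume is finite. Suppose that $N_A(r)>d(k+1)$. Then $A$ contains a subspace of dimension $d(k+1)+1$ on which the form
\[
r^2\|y\|^2-\|f\|^2
\]
is positive definite. By Lemma \ref{lem:deficiency}, this subspace meets $\overline{S_0}$ in a subspace of dimension at least $dk+1$. Positive definiteness of a finite matrix is stable under small perturbations. So we can find $dk+1$ pairs in $S_0$ such that the form is positive on each of their nontrivial linear combinations. Fix absolutely continuous representatives of these pairs, all supported in the interior of one compact interval $I_0$.

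Apply Lemma \ref{lem:pierce} to the compact intervals $I\subset I_0$ with $\gamma(I)>1/(72dr)$. We obtain at most $k$ points, which cut $I_0$ into closed intervals $K$. By \eqref{eqn:inner}, each of these satisfies $\gamma(K)\le1/(72dr)$.

Requiring $y$ to vanish at the cutting points imposes at most $dk$ linear conditions. So some nontrivial combination $(y,f)$ has $y=0$ at both endpoints of every $K$. Then $\one_Kf\in L^2_0(K)$ and $\one_Ky=T(\one_Kf)$. Theorem \ref{thm:T1} gives $r\|\one_Ky\|\le\|\one_Kf\|$. Squaring and summing over $K$, we obtain $r^2\|y\|^2\le\|f\|^2$, which is a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:T1} and \ref{thm:discrete}}\label{sec:proofs}

\subsection{The T1 Theorem}

\begin{proof}[Proof of Theorem \ref{thm:T1}]
Write $I=[s,u]$ and $G_t=G(s,t,u)$. The middle inequality is trivial.

For the first inequality, let $f=h_{t,e}$ and $g=h_{t,e'}$. By Lemma \ref{lem:haar},
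\[
\langle JTf(t),Tg(t)\rangle=\langle G_te,J^{-1}G_te'\rangle=\langle JG_te,G_te'\rangle .
\]
Both $Tf$ and $Tg$ vanish at $s$ and at $u$. Integrating \eqref{eqn:green} over $[s,t]$ and over $[t,u]$, and adding the absolute values, we get
\[
2|\langle JG_te,G_te'\rangle|\le\|f\|\|Tg\|+\|Tf\|\|g\|\le2\tau(I)\,\big|G_t^{\frac12}e\big|\,\big|G_t^{\frac12}e'\big| .
\]
Thus $\gamma(s,t,u)\le\tau(I)$.

We turn to the last inequality, and write $\gamma=\gamma(I)$. The function
\[
t\mapsto\tr\big(\Omega(s,u)^+\Omega(s,t)\big)
\]
is continuous and nondecreasing, and it increases by at most $d$ on $I$. Cut $I$ into $2d$ intervals on each of which it increases by at most $\frac12$. Each of these intervals $K=[p,q]$ satisfies $\Omega(p,q)\le\frac12\Omega(s,u)$. Fix one of them, and let $R_\pm$ be the matrices of Lemma \ref{lem:freeze}.

We first verify the hypothesis of the embedding theorem. We claim that for all $t\in K$,
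\begin{align}
\big\|\Omega(t,q)^{\frac12}JR_+\Omega(s,t)^{\frac12}\big\|&\le12\gamma,\label{eqn:corner1}\\
\big\|\Omega(p,t)^{\frac12}JR_-\Omega(t,u)^{\frac12}\big\|&\le12\gamma.\label{eqn:corner2}
\end{align}
Since $R_-+R_+$ is the orthogonal projection onto the range of $\Omega(s,u)$, the matrix in \eqref{eqn:corner1} equals $X_-^*JX+X_+^*JX$, where
\[
X\equiv R_+\Omega(s,t)^{\frac12},\qquad X_\pm\equiv R_\pm\Omega(t,q)^{\frac12}.
\]
Lemma \ref{lem:freeze} at the point $t$ gives $XX^*\le6G_t$ and $X_-X_-^*\le6G_t$. The same lemma at the point $q$ gives
\[
XX^*+X_+X_+^*=R_+\Omega(s,q)R_+^*\le6G_q .
\]
By Lemma \ref{lem:matrix}$(i)$, each of the two terms has norm at most $6\gamma$. This proves \eqref{eqn:corner1}. The proof of \eqref{eqn:corner2} is its mirror image, and uses Lemma \ref{lem:freeze} at $t$ and at $p$.

Now let $f\in L^2_0(I)$. We have $\xi_f(t)=(R_++R_-)\xi_f(t)$, and also $\xi_f(t)=-\int_t^uHf$. Using $J^{-1}=-J$, we find that for $t\in K$,
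\[
-Tf(t)=JR_+\int_s^pHf+JR_+\int_p^tHf-JR_-\int_t^qHf-JR_-\int_q^uHf .
\]
We estimate the $L^2(H)$ norm of each term on $K$.

The first term is constant. By \eqref{eqn:average} on $[s,p]$ and \eqref{eqn:corner1} with $t=p$, its norm is at most $12\gamma\|\one_{[s,p]}f\|$. In the same way, \eqref{eqn:corner2} with $t=q$ bounds the norm of the fourth term by $12\gamma\|\one_{[q,u]}f\|$.

For the second term, apply Theorem \ref{thm:hardy} on $K$ with
\[
W=H,\qquad V=(JR_+)^*H(JR_+).
\]
Since $\Omega(p,t)\le\Omega(s,t)$, the estimate \eqref{eqn:corner1} gives its hypothesis with $C_0=12\gamma$. So the norm of this term is at most $24d\gamma\|\one_Kf\|$. The reflected theorem and \eqref{eqn:corner2} give the same bound for the third term. Altogether,
\[
\|\one_KTf\|\le48\,d\,\gamma\,\|\one_Kf\|+12\sqrt2\,\gamma\,\|f\| .
\]
Taking the $\ell^2$ norm over the $2d$ intervals $K$ yields
\[
\|Tf\|\le\big(48d+24\sqrt d\big)\gamma\,\|f\|\le72\,d\,\gamma\,\|f\| .\qedhere
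\]
\end{proof}

\subsection{Lemmas at a Singular Endpoint}

In this subsection $H$ is integrable near $a$, and $\Lambda$ and $P$ are as in Theorem \ref{thm:discrete}. Set
\[
D_t^0\equiv\int_t^bPHP,\qquad D_t^1\equiv\int_a^tP^\perp HP^\perp,\qquad D_t\equiv D_t^0+D_t^1 .
\]
Fix $s\in(a,b)$. By Dini's theorem, $\Omega(s,t)[v]\to\infty$ as $t\to b$, uniformly over unit vectors $v\in\Lambda^\perp$. Also, $P\Omega(s,t)P$ increases to $D_s^0$. So by Lemma \ref{lem:matrix}$(ii)$, for every $\varepsilon>0$,
\begin{equation}\label{eqn:tail}
D_t^0\le\varepsilon\,P\Omega(s,t)P\qquad\text{for all $t$ close to $b$}.
\end{equation}

\begin{lemma}\label{lem:block}
Let $s\in(a,b)$ and $\varepsilon>0$. For all $t$ close to $b$,
\[
\Omega(s,t)\ge(1-\varepsilon)\big(P\Omega(s,t)P+P^\perp\Omega(s,t)P^\perp\big).
\]
\end{lemma}

\begin{proof}
Let $w\in\Lambda$ and $v\in\Lambda^\perp$. By \eqref{eqn:tail}, we can fix $c>s$ so that $\Omega(c,t)[w]\le\frac{\varepsilon^2}4\Omega(s,t)[w]$ for all $t>c$ and all $w$. For $t$ close to $b$, we also have $\Omega(s,c)[v]\le\frac{\varepsilon^2}4\Omega(s,t)[v]$ for all $v$. The Cauchy--Schwarz inequality on $[s,c]$ and on $[c,t]$ gives
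\[
|\langle\Omega(s,t)v,w\rangle|\le\varepsilon\,\Omega(s,t)[v]^{\frac12}\,\Omega(s,t)[w]^{\frac12}.
\]
Expanding $\Omega(s,t)[v+w]$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:limit}
We have
\[
\Gamma\equiv\lim_{c\to b}\ \sup_{c<s<t<u<b}\gamma(s,t,u)=\limsup_{t\to b}\big\|D_t^{\frac12}JD_t^{\frac12}\big\| .
\]
\end{lemma}

\begin{proof}
Choosing the vector $Pe$ in the minimum in \eqref{eqn:min} shows that $G(s,t,u)\le D_t$. By Lemma \ref{lem:matrix}$(i)$, this proves that $\Gamma$ is at most the right side.

For the converse, fix $s$ and $0<\varepsilon<1$. For $t$ close to $b$, we have \eqref{eqn:tail} and $P^\perp\Omega(s,t)P^\perp\ge(1-\varepsilon)D_t^1$. With Lemma \ref{lem:block}, these give
\[
\Omega(s,t)\ge(1-\varepsilon)^2\big(\varepsilon^{-1}D_t^0+D_t^1\big).
\]
Fix such a $t$. For $u$ close to $b$, we have $P\Omega(t,u)P\ge(1-\varepsilon)D_t^0$ by Lemma \ref{lem:matrix}$(ii)$, and $P^\perp\Omega(t,u)P^\perp\ge\varepsilon^{-1}D_t^1$. Lemma \ref{lem:block}, with left endpoint $t$, then gives
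\[
\Omega(t,u)\ge(1-\varepsilon)^2\big(D_t^0+\varepsilon^{-1}D_t^1\big).
\]
Every $X\ge0$ satisfies $\varepsilon^{-1}X[x]+X[x']\ge(1+\varepsilon)^{-1}X[x+x']$. Inserting the last two displays in \eqref{eqn:min}, we conclude that $G(s,t,u)\ge(1-\varepsilon)^3D_t$.

Thus, for every $s$ and every $t$ close to $b$, there is a $u$ with
\[
\gamma(s,t,u)\ge(1-\varepsilon)^3\big\|D_t^{\frac12}JD_t^{\frac12}\big\| .
\]
Since $s$ and $\varepsilon$ were arbitrary, the lemma follows.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:discrete} and the Corollaries}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
If $1/r<\Gamma$, we can choose infinitely many disjoint triples with $\gamma>1/r$, so $\kappa(r)=\infty$.

If $1/r>\Gamma$, there is a $c$ such that no such triple lies in $(c,b)$. In a disjoint family, at most one interval $[s,u]$ contains $c$. Since $\gamma(s,t,u)\le\tr\Omega(s,u)$, at most $r\int_a^c\tr H$ of them lie in $(a,c)$. So $\kappa(r)<\infty$.

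The distance from $0$ to $\ess(A)$ is the threshold beyond which $N_A(r)$ is infinite. Therefore Theorem \ref{thm:count} gives
\[
\frac1{72\,d\,\Gamma}\le\dist\big(0,\ess(A)\big)\le\frac1\Gamma .
\]

It remains to compute $\Gamma$ from Lemma \ref{lem:limit}. With respect to $\C^d=\Lambda\oplus\Lambda^\perp$, the matrix $D_t^{\frac12}JD_t^{\frac12}$ is skew-Hermitian with blocks $(D_t^j)^{\frac12}J(D_t^k)^{\frac12}$, where $j,k\in\{0,1\}$. The block with $j=k=0$ tends to zero.

If $P^\perp JP^\perp\ne0$, the norm of the block with $j=k=1$ tends to infinity, because $D_t^1\to\infty$ uniformly on the unit sphere of $\Lambda^\perp$. Then $\Gamma=\infty$, which proves $(i)$. If $P^\perp JP^\perp=0$, that block vanishes and $\Gamma=L$, which proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ideal}]
We have $\kappa(r)\ge k$ exactly when $\gamma_k>1/r$. So $\gamma_k\to0$ exactly when $\kappa$ is finite everywhere. By Theorem \ref{thm:count}, this is equivalent to discreteness of the spectrum.

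If $r>1/\gamma_k$, then $N_A(r)\ge k$, and so $|\lambda_k|<r$. If $72dr\le1/\gamma_k$, then $\kappa(72dr)\le k-1$. Hence $N_A(r)\le dk$, and so $|\lambda_{dk+1}|\ge r$. This proves the two inequalities.

The singular values of $(A-i)^{-1}$ are $(1+\lambda_k^2)^{-\frac12}$. Membership in an ideal is preserved when a sequence of singular values is decreased, multiplied by a constant, changed in finitely many terms, or has each term repeated $d$ times. This gives the statement about ideals. The statement about $\mathcal S_p$ follows by writing $\sum_k\min(1,\gamma_k)^p$ in terms of the distribution function $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
Since $JY'=(\lambda W-Q)Y$ and $\lambda W-Q$ is Hermitian, $Y^*JY$ is constant. Hence $Y^*JY=J$. The map $\tilde f\mapsto Y\tilde f$ is unitary from $L^2(H)$ onto $L^2(W)$. For $y=Y\tilde y$ and $f=Y\tilde f$, we have
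\[
Jy'+Qy=W(f+\lambda y)\iff JY\tilde y'=WY\tilde f\iff J\tilde y'=H\tilde f .
\]
So $A-\lambda$ is unitarily equivalent to a self-adjoint realization of \eqref{eqn:system}, and Theorem \ref{thm:count} applies. If $Q$ and $W$ are integrable near $a$, then $Y$ is bounded near $a$. So $H$ is integrable there, and Theorem \ref{thm:discrete} applies as well.
\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that an estimate $N_A(r)\le C_1(\kappa(C_2r)+1)$ holds for all systems of size $d$. We show that $C_1\ge d$, and that $C_2\ge d$ when $d$ is even.

First let $H$ be the identity on $(0,1)$, with the boundary condition $y(0)=y(1)$. Then $0$ is an eigenvalue of multiplicity $d$, while $\gamma\le\frac14$. Letting $r\to0$ gives $C_1\ge d$.

For the second claim we adapt the standard example, with widely separated time constants, that saturates the Enns--Glover bound. Let $d=2n$ and $\alpha_j=\beta^j$ for $1\le j\le n$, where $\beta$ is large. On $(0,\infty)$, take
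\[
J=\begin{pmatrix}0&-\mathrm{Id}\\ \mathrm{Id}&0\end{pmatrix},\qquad
H=\begin{pmatrix}vv^*&0\\0&ww^*\end{pmatrix},\qquad
v_j=\sqrt{2\alpha_j}\,e^{-\alpha_jt},\quad w_j=\sqrt{2\alpha_j}\,e^{\alpha_jt}.
\]
The coefficients are real, so self-adjoint realizations exist. Let $\Delta=\diag(\alpha_j)$, and let $C$ be the positive matrix with entries $2\sqrt{\alpha_j\alpha_k}/(\alpha_j+\alpha_k)$. Then
\[
G(s,t,u)\le D_t\le ZZ^*,\qquad\text{where }Z=\diag\big(e^{-t\Delta}C^{\frac12},\,e^{t\Delta}C^{\frac12}\big).
\]
By Lemma \ref{lem:matrix}$(i)$, every triple satisfies $\gamma\le\|Z^*JZ\|=\|C\|$. Moreover, $\|C\|\to1$ as $\beta\to\infty$.

On the other hand, for $\psi\in C_c^\infty(0,\infty)$, put
\[
\phi=\prod_k\big(1+\alpha_k^{-1}\partial\big)\psi,\qquad
\psi_j=\prod_{k\ne j}\big(1+\alpha_k^{-1}\partial\big)\psi,\qquad
\eta_j=\alpha_j^{-1}w_j\psi_j .
\]
Then $\eta'=w\phi$. So $y=(\eta,0)$ and $f=(0,|w|^{-2}w\phi)$ form a pair in $S_0$, with
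\[
\|f\|=\|\phi\|_{L^2},\qquad\|y\|=2\Big\|\sum_j\psi_j\Big\|_{L^2}.
\]
Replacing $\psi(t)$ by $\psi(t/\ell)$ and letting $\ell\to\infty$, we get $\|y\|/\|f\|\to2n=d$. Translating $\psi$ produces infinitely many such pairs with disjoint supports. Hence $N_A(r)=\infty$ for every $r>1/d$. This forces $C_2\ge d/\|C\|$, and therefore $C_2\ge d$.
\end{remark}

\end{document}
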